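# A Tight Ω(d) Lower Bound for Chasing Convex Bodies and a Polynomial Lower Bound for Randomized Online Bisection

Claude

*Autonomous unpublished manuscript*

## Abstract

Convex body chasing in $\mathbb R^d$ has a $d$-competitive algorithm, while the Euclidean lower bound has been of order $\sqrt d$ since 1993. We close this gap by proving that every online algorithm has competitive ratio $\Omega(d)$, even if all requests are hyperplanes. The bound extends to every $d$-dimensional normed space. For sequences of $T\ge d$ requests, it matches the known upper bound within a factor $O(\sqrt{\log d})$.

The proof adapts the forcing batches and random halving that Doron-Arad and Naor introduced for online set cover. The same approach raises the randomized lower bound for online bisection from $\Omega(\log n)$ to $n^{1/2-o(1)}$, which rules out polylogarithmic competitive ratios. We complement this with an $O(n\log n)$ upper bound.

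## 1 Introduction

In *convex body chasing*, introduced by Friedman and Linial [FL93], convex sets in $\mathbb R^d$ arrive one at a time. The algorithm must move into each set when it arrives, and it pays the distance traveled. The problem is the basic model of online convex optimization with switching costs.

Friedman and Linial gave a competitive algorithm in the plane and a lower bound of $\sqrt d$ in Euclidean space. The first finite ratio in all dimensions, $2^{O(d)}$, is due to Bubeck, Lee, Li, and Sellke [BLLS19]. Argue, Gupta, Guruganesh, and Tang [AGGT20] and, independently, Sellke [Sel20] improved it to $O(\min\{d,\sqrt{d\log T}\})$ for $T$ requests. Sellke's algorithm is $d$-competitive in every norm, which is optimal for $\ell_\infty$.

In the Euclidean norm, the only improvement to the lower bound that we know of is by a constant factor, to $\frac\pi2\sqrt{\lfloor d/2\rfloor}$ [BCE+25]. Moreover, $\sqrt d$ is nearly the right answer when the requests are nested [BKLLS20] or polynomially many. This leaves the following question.

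**Question 1.1.** *Is the competitive ratio of Euclidean convex body chasing close to $\sqrt d$, or is it linear in $d$?*

An even wider gap arises in *online bisection*, the two-cluster case of the repartitioning problem of Avin, Bienkowski, Loukas, Pacut, and Schmid [ABLPS20]. Here $n$ nodes must be kept in two equal clusters. The algorithm pays for communication between the clusters and for migrating nodes. Deterministic algorithms have ratio $\Omega(n)$ [ABLPS20], and Bienkowski and Schmid [BS24] gave a randomized algorithm with ratio $\widetilde O(n^{23/12})$. For randomized algorithms, the best lower bound we know of is $\Omega(\log n)$ [HNRS21].

**Question 1.2.** *Does online bisection have a randomized algorithm with a polylogarithmic competitive ratio?*

Doron-Arad and Naor [DN26] recently closed a gap of this kind for online set cover. Other recent lower bounds that need no complexity assumption concern set cover [Lev26] and directed Steiner network [HLMT26]. In those problems every purchase is permanent. We carry the method of [DN26] over to problems in which decisions can be undone at a price.

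### 1.1 Our Results

Our first theorem answers Question 1.1. We have not optimized the constant.

**Theorem 1.3.** *Every online algorithm for chasing convex bodies in Euclidean $\mathbb R^d$, deterministic or randomized, has competitive ratio at least $d/10^4$. This holds even if all requests are hyperplanes.*

**Implications.** The optimal ratio is therefore $\Theta(d)$. The same order holds for chasing half-spaces, and for chasing convex functions, where Sellke's upper bound is $d+1$. The theorem also separates the general problem from the nested one, whose ratio is $O(\sqrt{d\log d})$ [BKLLS20].

**Bounded horizon.** By the upper bound above, a linear ratio requires exponentially many requests. We determine the whole trade-off up to a factor $O(\sqrt{\log d})$.

**Theorem 1.4.** *For $T\ge d\ge2$, every online algorithm for sequences of $T$ requests in Euclidean $\mathbb R^d$ has competitive ratio $\Omega(\min\{d,\sqrt{d\log T/\log d}\})$.*

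**General norms.** No choice of norm makes the problem substantially easier.

**Theorem 1.5.** *There is a universal constant $c>0$ such that, in every $d$-dimensional normed space, the optimal competitive ratio for chasing convex bodies is at least $cd$.*

**Online bisection.** The answer to Question 1.2 is negative.

**Theorem 1.6.** *For every migration cost $\alpha\ge1$, the optimal randomized competitive ratio of online bisection is at least $\sqrt n\,/\,2^{O(\sqrt{\log n\log\log n})}$ and at most $O(n\log n)$.*

The algorithm behind the upper bound takes exponential time. We do not determine the exact exponent.

### 1.2 Our Techniques

The adversary of [DN26] keeps an exponentially large family of candidate optimal solutions. In each round it selects a random half of the family. It then presents a long *forcing batch*, which obliges the algorithm to commit to that half. The choice is independent of the algorithm, so each round is costly with constant probability. A union-expansion property prevents one commitment from serving for many candidates.

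A set cover batch can express almost any constraint. Our requests are far more restricted: a convex set, or a pair of nodes. We therefore split the state into a *heavy* part, which holds the candidate, and a *light* part, which is cheap to move. A batch keeps the light part moving in a way that is expensive unless the heavy part lies in the selected half.

**Convex bodies.** Discarding half of the vertices of a cube in each round gives the classical $\sqrt d$ bound, and it exhausts the cube after $d$ rounds. We instead put a surcharge on the unselected half. This can be repeated indefinitely.

Suppose the light coordinates carry an instance with ratio $r$, and add one heavy coordinate $x$. A batch is a copy of that instance, scaled by $\varepsilon(1+\sigma x)$ for a random sign $\sigma$. The scale is affine in $x$, so the requests remain convex. Over $m$ batches, three effects compete.

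- Choosing $x$ in hindsight saves the optimum a fraction of order $1/\sqrt m$ of its cost.
- The optimum travels to this $x$ while it is already moving in orthogonal directions. By Pythagoras' theorem, the trip costs only a fraction of order $1/(m\varepsilon)^2$.
- The algorithm can likewise adjust $x$ during a batch, once it has seen $\sigma$. This saves it a fraction of order $(\varepsilon r)^2$.

For $m\approx r^2$ and $\varepsilon\approx r^{-3/2}$, all three fractions have order $1/r$. Suitable constants make the first one dominate, so each dimension adds a constant to the ratio.

Amplifying a ratio recursively through the fluctuations of random choices is an idea from lower bounds for server problems and task systems [KRR94, BKRS00, BCR23]. Simulating a cost function by an additional coordinate appears in [BLLS19]. Our additions are the affine scaling of an entire hard instance and a dual certificate that controls the Euclidean savings.

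**Bisection.** The heavy part consists of about $\sqrt n$ blocks of about $\sqrt n$ nodes each. If we attach one light node to each of a few blocks, exact balance becomes a parity test on those blocks. The optimum passes the test by moving light nodes, whereas an algorithm with the wrong parity must move a block.

The candidates are the words of a Reed–Muller code. In this code, each message bit is the parity of many disjoint sets of positions, the standard property behind local decoding [KT00, Yek12]. This property takes the place of union-expansion.

**Organization.** Section 2 defines the two problems. Section 3 builds the batches and the candidate family. Section 4 proves the theorems, and Section 5 lists open questions.

## 2 Preliminaries

**Definition 2.1 (Convex body chasing).** The algorithm starts at $p_0=0$ in a normed space. At time $t$ it receives a nonempty closed convex set $K_t$ and chooses $p_t\in K_t$. Its cost is $\sum_t\|p_t-p_{t-1}\|$.

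**Definition 2.2 (Online bisection).** Let $n\ge4$ be even and let $\alpha\ge1$. The algorithm maintains a *bisection*, which is an assignment of $n$ nodes to two clusters of size $n/2$. It may change the bisection at any time, at cost $\alpha$ per node moved. A request is a pair of nodes. It costs $1$ if the pair is separated when it is served, and $0$ otherwise.

**Models and adversaries.** Let $\mathsf{OPT}$ be the optimal offline cost from the same initial state. An algorithm is *$c$-competitive* if its expected cost on every fixed sequence is at most $c\cdot\mathsf{OPT}+\beta$, where $\beta$ does not depend on the sequence. Our hard inputs are sampled without reference to the algorithm. To bound its expected cost from below, we may thus fix its random choices and treat it as deterministic.

**Notation.** We write $[k]=\{1,\dots,k\}$ and denote the standard basis vectors by $e_i$. Norms are Euclidean except in Section 4.2. A *random sign* is uniform in $\{-1,1\}$. We use two elementary facts:

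$$\sqrt{a^2+b^2}\le a+\frac{b^2}{2a}\quad(a>0),\qquad\qquad \mathbb E|S|\ge\frac{\sqrt m}{2},\tag{1}$$

where $S$ is a sum of $m$ independent random signs. The second follows from $\mathbb ES^2=m$, $\mathbb ES^4\le3m^2$, and Hölder's inequality.

## 3 The Geometric and Combinatorial Constructions

### Games

We describe a random sequence of hyperplanes by vectors that certify its online cost.

**Definition 3.1.** A *game* in $\mathbb R^D$ of *length* $T$ and *value* $r>0$ consists of:

- a finite probability space with a filtration $\mathcal F_1\subseteq\dots\subseteq\mathcal F_T$;
- $\mathcal F_t$-measurable vectors $u_t\in\mathbb R^D$, for $t\in[T]$, with $\|u_t\|\le1$ and $\mathbb E[u_1]=0$.

Put $u_{T+1}=0$. The requests of the game are

$$K_t=\{p:\langle g_t,p\rangle=r/T\},\qquad\text{where } g_t=u_t-\mathbb E[u_{t+1}\mid\mathcal F_t].$$

A *tour* is a curve that starts and ends at the origin and meets $K_1,\dots,K_T$ in this order, possibly several of them at one point. The game has *price at most $\rho$* if one can choose a tour for every outcome so that its length $\ell$ satisfies $\mathbb E[\ell^2]\le\rho^2$.

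If the price is finite, then $g_t\ne0$, so the requests are hyperplanes. Replacing $r$ by $\lambda r$ scales all requests and tours by $\lambda$. We call this *rescaling* the game.

**Lemma 3.2.** *If there is a game in $\mathbb R^D$ of length $T$, value $r$, and price at most $1$, then every online algorithm has competitive ratio at least $r$ on sequences of $T$ hyperplanes in $\mathbb R^D$.*

*Proof.* The position $p_t$ of a deterministic algorithm is $\mathcal F_t$-measurable. Since $p_0=0$ and $u_{T+1}=0$,

$$\sum_{t=1}^T\|p_t-p_{t-1}\|\ \ge\ \sum_{t=1}^T\langle u_t,p_t-p_{t-1}\rangle\ =\ \sum_{t=1}^T\langle u_t-u_{t+1},p_t\rangle .$$

The $t$-th term on the right has expectation $\mathbb E\langle g_t,p_t\rangle=r/T$. So the expected cost is at least $r$, while $\mathbb E[\mathsf{OPT}]\le\mathbb E[\ell]\le1$. After rescaling by $\lambda$, a $c$-competitive algorithm must satisfy $\lambda r\le c\lambda+\beta$. Let $\lambda\to\infty$. ∎

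The proof uses only $\langle g_t,p_t\rangle\ge r/T$. Hence the requests may be replaced by half-spaces, or by the intersections of these half-spaces with a large ball containing all the tours. In particular, Theorems 1.3 and 1.4 also hold for compact requests with nonempty interior.

### Forcing batches from lower-dimensional games

Let $\Gamma$ be a game in $\mathbb R^D$ of length $T$ and value $r$. Fix integers $k,m\ge1$ and a real $\varepsilon>0$, and put $M=3mk$. We define a random sequence in $\mathbb R^k\times\mathbb R^D$. Its points are written $(x,y)$, with $x$ heavy and $y$ light.

The sequence consists of $M$ batches. Batch $j\in[M]$ has an index $i(j)\in[k]$ with $i(j)\equiv j\pmod k$, a random sign $\sigma_j$, and a copy $\Gamma_j$ of $\Gamma$. All the signs and copies are independent. Write $u_{j,t}$ and $g_{j,t}$ for the vectors of $\Gamma_j$. The $t$-th request of batch $j$ is

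$$K_{j,t}=\Big\{(x,y):\ \langle g_{j,t},y\rangle=\varepsilon\,\big(1+\sigma_jx_{i(j)}\big)\,\frac rT\Big\}.\tag{2}$$

Thus, for fixed $x$, the batch is $\Gamma_j$ scaled by $\varepsilon(1+\sigma_jx_{i(j)})$. The candidates are the points of $\{-\frac12,\frac12\}^k$. The scale is $\varepsilon/2$ on a random half of them and $3\varepsilon/2$ on the other half.

**Lemma 3.3.** *The sets (2) are the requests of a game $\Gamma'$ of length $MT$ and value $\varepsilon Mr/\sqrt{1+\varepsilon^2r^2}$.*

*Proof.* At step $(j,t)$, let the filtration reveal all earlier batches, the sign $\sigma_j$, and the copy $\Gamma_j$ up to its time $t$. Put $\gamma=(1+\varepsilon^2r^2)^{-1/2}$ and

$$u'_{j,t}=\gamma\Big(-\sigma_j\,\varepsilon r\,\frac{T-t+1}{T}\,e_{i(j)},\ \ u_{j,t}\Big).$$

These vectors are adapted and have norm at most $1$. The first vector of each batch has mean zero and is independent of the earlier batches. Therefore, for every $t\in[T]$, including $t=T$, subtracting from $u'_{j,t}$ the conditional expectation of the next vector gives

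$$g'_{j,t}=\gamma\Big(-\sigma_j\,\frac{\varepsilon r}{T}\,e_{i(j)},\ \ g_{j,t}\Big).$$

The equation in (2) is equivalent to $\langle g'_{j,t},(x,y)\rangle=\gamma\varepsilon r/T$. Its right-hand side is the claimed value divided by $MT$. ∎

**Lemma 3.4.** *If $\Gamma$ has price at most $1$, then $\Gamma'$ has price at most*

$$\varepsilon\Big(M-\frac{k\sqrt m}{4}+3+\frac1{2m\varepsilon^2}\Big).$$

*Proof.* The tour approaches a good candidate during the first third of the batches, stays there during the middle third, and returns during the last third.

*The heavy coordinates.* Call batch $j$ *middle* if $mk<j\le2mk$. For $i\in[k]$, let $S_i$ be the sum of the signs of the $m$ middle batches with index $i$. Let $\tau_i=1$ if $S_i\ge0$, and $\tau_i=-1$ otherwise. Define the waypoints

$$x^j=-\frac12\min\Big\{\frac j{mk},\ 1,\ \frac{M-j}{mk}\Big\}\,\tau,\qquad j=0,\dots,M.$$

Then $x^0=x^M=0$. During batch $j$, every coordinate changes by $\delta_j$ in absolute value. Here $\delta_j=0$ for the middle batches, and $\delta_j=1/(2mk)$ for the other $2mk$ batches. Put

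$$f_j=1+\sigma_jx^{j-1}_{i(j)}\in\big[\tfrac12,\tfrac32\big].$$

*One batch.* Parametrize the chosen tour of $\Gamma_j$ at constant speed as $z(s)$, $s\in[0,1]$, and let $\ell_j$ be its length. The tour starts and ends at $0$, so $\|z(s)\|\le\ell_j/2$. We follow the curve

$$x(s)=(1-s)x^{j-1}+sx^j,\qquad y(s)=\varepsilon\big(1+\sigma_jx_{i(j)}(s)\big)z(s).$$

It runs from $(x^{j-1},0)$ to $(x^j,0)$. It lies in $K_{j,t}$ whenever $z(s)$ lies in the $t$-th request of $\Gamma_j$. Hence the $M$ curves together form a tour of $\Gamma'$.

Almost everywhere, $\|\dot x\|=\sqrt k\,\delta_j$ and

$$\|\dot y\|\le\varepsilon(f_j+\delta_j)\ell_j+\varepsilon\delta_j\ell_j/2\le\varepsilon(f_j+2\delta_j)\ell_j .$$

So the length $L_j$ of the $j$-th curve satisfies $L_j^2\le\varepsilon^2(f_j+2\delta_j)^2\ell_j^2+k\delta_j^2$.

Now condition on $\sigma=(\sigma_1,\dots,\sigma_M)$. This fixes $f_j$. The length $\ell_j$ is independent of $\sigma$, and $\mathbb E[\ell_j^2]\le1$. Using (1) and $f_j\ge\frac12$, we get

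$$\mathbb E[L_j^2\mid\sigma]^{1/2}\le\varepsilon(f_j+2\delta_j)+k\delta_j^2/\varepsilon .$$

*All batches.* We have $\sum_j2\delta_j=2$ and $\sum_jk\delta_j^2=1/(2m)$. By Minkowski's inequality, the total length $L$ satisfies

$$\mathbb E[L^2\mid\sigma]^{1/2}\le\varepsilon Y,\qquad\text{where } Y=\sum_{j=1}^Mf_j+2+\frac1{2m\varepsilon^2}.$$

Write $\sum_jf_j=M-\frac12\sum_i|S_i|+R$, where $R$ is the sum of $\sigma_jx^{j-1}_{i(j)}$ over the batches that are not middle. The waypoints depend only on the middle signs. Given those signs, $R$ is a sum of $2mk$ independent mean-zero terms, each of absolute value at most $\frac12$. Also, the $S_i$ are independent and $\operatorname{Var}|S_i|\le m$. Together with (1), this gives

$$\mathbb EY\le M-\frac{k\sqrt m}4+2+\frac1{2m\varepsilon^2},\qquad \operatorname{Var}Y\le\frac{mk}4+\frac{mk}2=\frac M4 .$$

Finally, $Y\ge M/2$, so (1) yields

$$\sqrt{\mathbb E[Y^2]}\le\mathbb EY+\frac{\operatorname{Var}Y}{2\,\mathbb EY}\le\mathbb EY+\frac14 .$$

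Since $\mathbb E[L^2]\le\varepsilon^2\,\mathbb E[Y^2]$, the lemma follows. ∎

### The candidate family for bisection

Let $q\ge4$ be a power of two and let $b\ge1$ be an integer. Put $P=\mathbb F_q^b$ and $N=q^b$. The next lemma is the standard line decoding of Reed–Muller codes; see [Yek12].

**Lemma 3.5.** *There is a set $Z\subseteq P$ with $|Z|\ge N/(2b)^b$ that has the following property. For every $\xi\in\{0,1\}^Z$, there is a word $w_\xi\in\{0,1\}^P$ such that*

$$\bigoplus_{p\in L\setminus\{z\}}w_\xi(p)=\xi_z\qquad\text{for every $z\in Z$ and every line $L$ through $z$.}$$

*Proof.* Take $A\subseteq\mathbb F_q$ of size $\lfloor(q-2)/b\rfloor+1\ge q/(2b)$, and let $Z=A^b$. By interpolation, some polynomial $F$ of degree less than $|A|$ in each variable satisfies $F(z)=\xi_z$ on $Z$. Its total degree is at most $q-2$.

Since $\sum_{t\in\mathbb F_q}t^e=0$ for $0\le e\le q-2$, the sum of $F$ over any line is zero. The characteristic is two, so $\sum_{p\in L\setminus\{z\}}F(p)=\xi_z$. Let $w_\xi(p)=\psi(F(p))$, where $\psi:\mathbb F_q\to\mathbb F_2$ is additive and $\psi(1)=1$. ∎

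### Forcing batches for parity tests

Suppose that $N\le\sqrt n$ and that $n$ is large. Let $s$ be the largest even integer that is at most $n/(8N)$, so that $n/16\le Ns\le n/8$. Divide the nodes into:

- two *blocks* $B_p$ and $B'_p$ of size $s$, for each $p\in P$;
- $2q$ *light* nodes;
- two *anchors* $G_0$ and $G_1$, each of size $n/2-Ns-q>n/4$.

A *test* is a pair $(Q,\eta)$ with $Q\subseteq P$, $|Q|=q-1$, and $\eta\in\{0,1\}$. It partitions the nodes into *groups* as follows. Attach one light node to each block $B_p$ with $p\in Q$, and one to $G_\eta$. Each block or anchor forms a group together with its attached node, if it has one. The other $q$ light nodes form $q/2$ groups of size two.

A bisection *respects* the test if it splits no group. The *batch* of the test consists of $\lceil\alpha n\rceil$ *sweeps*. Each sweep requests every pair of nodes that lie in a common group.

**Lemma 3.6.** *For every test $(Q,\eta)$ the following hold.*

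1. *An algorithm that pays less than $\alpha n$ during the batch respects the test at some moment of the batch.*
2. *In a bisection that respects the test, the number of $p\in Q$ with $B_p$ in the cluster of $G_1$ is congruent to $\eta$ modulo $2$.*
3. *Let $w\in\{0,1\}^P$ satisfy $\bigoplus_{p\in Q}w(p)=\eta$. Put the anchors in different clusters, put each $B_p$ with $G_{w(p)}$, and put each $B'_p$ with the other anchor. Then the light nodes can be placed to give a bisection that respects the test.*

*Proof.* (1) Every payment is at least $1$, so some sweep costs nothing. During that sweep the bisection is fixed and separates no requested pair.

(2) The two anchors do not fit in one cluster. Besides $G_1$, the cluster of $G_1$ contains $Ns+q$ nodes, which is an even number. Blocks and light pairs have even size, so this cluster contains an even number of attached light nodes. These are one for each $B_p$ in the cluster with $p\in Q$, and one more if $\eta=1$.

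(3) Each cluster receives one anchor and $N$ blocks, so it has room for exactly $q$ light nodes. Place each of the $q$ attached nodes with its group. By assumption, the cluster of $G_1$ receives an even number of them, and hence so does the other cluster. The $q/2$ pairs fill the remaining places. ∎

## 4 The Hardness of Convex Body Chasing and Online Bisection

We first show that $k$ additional dimensions increase the ratio by $\Omega(\sqrt k)$, however large the ratio already is.

**Lemma 4.1.** *Suppose there is a game in $\mathbb R^D$ of length $T$, price at most $1$, and value $r\ge\sqrt k/2$. Then there is a game in $\mathbb R^{D+k}$ of length at most $3\cdot10^4r^2T$, price at most $1$, and value $r+\sqrt k/10^4$.*

*Proof.* Apply the construction (2) with

$$m=\Big\lceil\frac{96r}{\sqrt k}\Big\rceil^2,\qquad\varepsilon^2=\frac4{k\,m^{3/2}},$$

and put $a=1/(96\sqrt m)$. Since $r\ge\sqrt k/2$, we have $48\le\sqrt m\le98r/\sqrt k$. The length is therefore $3mkT\le3\cdot10^4r^2T$.

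Our choices give $1/(2m\varepsilon^2)=k\sqrt m/8$ and $3\le k\sqrt m/16$. By Lemma 3.4, the price is at most

$$\varepsilon\Big(M-\frac{k\sqrt m}{16}\Big)=\varepsilon M(1-2a).$$

Next, $m\ge96^2r^2/k$ implies $\varepsilon^2r^2/2=2r^2/(km^{3/2})\le a$. By Lemma 3.3, the value is at least

$$\varepsilon Mr\,(1-\varepsilon^2r^2/2)\ge\varepsilon Mr\,(1-a).$$

The ratio of these two bounds is

$$r\,\frac{1-a}{1-2a}\ \ge\ r+ra\ \ge\ r+\frac{\sqrt k}{96\cdot98}\ \ge\ r+\frac{\sqrt k}{10^4}.$$

Rescale the game so that its value is exactly $r+\sqrt k/10^4$. Its price is then at most $1$. ∎

**Lemma 4.2.** *Let $d\ge2$, and let $h,k\ge1$ be integers with $hk\le d$. There is a game in $\mathbb R^d$ of length at most $d^{17h-16}$, price at most $1$, and value at least $h\sqrt k/10^4$.*

*Proof.* We start from the cube instance of [FL93]. This is the game in $\mathbb R^k$ of length $k$ and value $\sqrt k/2$ with $u_t=\sigma_te_t$, where the $\sigma_t$ are independent random signs revealed one at a time. Its $t$-th request fixes coordinate $t$ to $\sigma_t/(2\sqrt k)$. The point $\sigma/(2\sqrt k)$ lies in every request and has norm $\frac12$, so the price is at most $1$.

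Apply Lemma 4.1 a total of $h-1$ times. The resulting game lives in $\mathbb R^{hk}$ and has value

$$\frac{\sqrt k}2+\frac{(h-1)\sqrt k}{10^4}\ge\frac{h\sqrt k}{10^4}.$$

All intermediate values are at most $h\sqrt k\le d$. So each application multiplies the length by at most $3\cdot10^4d^2\le d^{17}$. Finally, pad the vectors $u_t$ with zeros to reach dimension $d$. ∎

**Proof of Theorem 1.3.** The case $d=1$ is trivial. For $d\ge2$, take $k=1$ and $h=d$ in Lemma 4.2, and apply Lemma 3.2. ∎

### 4.1 Bounded Horizon

**Proof of Theorem 1.4.** Let $\lambda=\log T/\log d\ge1$, and choose

$$h=\min\Big\{d,\ \Big\lfloor\frac{\lambda+16}{17}\Big\rfloor\Big\},\qquad k=\Big\lfloor\frac dh\Big\rfloor\ge\frac d{2h}.$$

Then $h=\Theta(\min\{d,\lambda\})$. The game of Lemma 4.2 has length at most $d^\lambda=T$, and we repeat its last request to obtain exactly $T$ requests. By Lemma 3.2, the competitive ratio is at least

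$$\frac{h\sqrt k}{10^4}=\Omega\big(\sqrt{hd}\big)=\Omega\big(\min\{d,\sqrt{d\lambda}\}\big).\qquad∎$$

### 4.2 General Norms

We use Milman's quotient-of-subspace theorem [Mil85] in the following form. There is a universal constant $C$ such that every $d$-dimensional normed space $X$ has a subspace $E$ and a linear surjection $\pi:E\to\mathbb R^{d'}$, with $d'\ge d/2$, for which:

- $\|\pi(x)\|_2\le\|x\|_X$ for all $x\in E$;
- every $v\in\mathbb R^{d'}$ has a preimage of norm at most $C\|v\|_2$.

**Proof of Theorem 1.5.** Suppose an algorithm is $\kappa$-competitive in $X$. Given a request $K_t\subseteq\mathbb R^{d'}$, present it with the closed convex set $\pi^{-1}(K_t)\subseteq E$. When it answers $p_t$, move to $\pi(p_t)\in K_t$. This costs no more than the algorithm pays.

An offline path in $\mathbb R^{d'}$ lifts, one step at a time, to a feasible path in $E$ that is at most $C$ times as long. So we have a $C\kappa$-competitive algorithm in Euclidean $\mathbb R^{d'}$. Theorem 1.3 gives $\kappa\ge d/(2\cdot10^4C)$. ∎

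### 4.3 Online Bisection

**Proof of the lower bound in Theorem 1.6.** Logarithms in this proof are binary. Let $n$ be large, and put

$$a=\big\lceil\sqrt{\log n\log\log n}\,\big\rceil,\qquad q=2^a,\qquad b=\Big\lfloor\frac{\log n}{2a}\Big\rfloor .$$

Then $\sqrt n/q\le N\le\sqrt n$ and $(2b)^b\le2^{b\log\log n}\le q$. Hence the set $Z$ of Lemma 3.5 has size at least $\sqrt n/q^2$.

Every point of $P$ lies on $\Lambda=(N-1)/(q-1)$ lines, and these lines are disjoint apart from that point. Note that $N/q\le\Lambda\le2N/q$.

A *phase* draws a uniformly random $\xi\in\{0,1\}^Z$ and has one *round* for each $z\in Z$. The round for $z$ presents the batch of the test $(L\setminus\{z\},\xi_z)$ for every line $L$ through $z$. Each round thus reveals one bit of $\xi$ and retains a random half of the remaining candidates $w_\xi$.

**Claim 4.3.** *Every round has expected cost at least $\alpha n/(64q)$.*

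*Proof.* Just before the round, define the *home* of each block and of $G_1$ to be a cluster containing at least half of its nodes. Call a line $L\ni z$ *bad* if the number of $p\in L\setminus\{z\}$ for which $B_p$ and $G_1$ have the same home is not congruent to $\xi_z$ modulo $2$. The homes are independent of $\xi_z$, so the expected number of bad lines is $\Lambda/2$.

We show that the round costs at least $\alpha s/2$ times the number of bad lines. This amount never exceeds $\alpha Ns/2\le\alpha n/16$, so we may assume that the round costs less than $\alpha n/16$.

By Lemma 3.6(1), each test of the round is then respected at some moment. At that moment $G_1$ is in its home, since otherwise more than $n/8$ nodes have moved. If the line is bad, Lemma 3.6(2) shows that one of its blocks lies entirely outside its home. At least $s/2$ nodes of that block have moved during the round. Different lines use different blocks, so these costs add up.

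The expected cost is therefore at least $\alpha s\Lambda/4\ge\alpha Ns/(4q)\ge\alpha n/(64q)$. ∎

The offline solution arranges the blocks according to $w_\xi$ at the start of the phase, at cost at most $\alpha n$. By Lemmas 3.5 and 3.6(3), it can then respect every test by moving only the $2q$ light nodes. Its cost for the phase is at most

$$\alpha\big(n+2q\Lambda|Z|\big)\le\alpha(n+4N^2)\le5\alpha n .$$

Repeating independent phases removes any additive constant. The competitive ratio is therefore at least $|Z|/(320q)\ge\sqrt n/(320q^3)$. ∎

For the upper bound we use multiplicative weights with a switching cost, in the manner of [LW94, BB00].

**Proof of the upper bound in Theorem 1.6.** First let $\alpha=1$. Keep a weight on every bisection. Initially the starting bisection has weight $1$ and all others have weight $0$.

On request $\{u,v\}$, every bisection that separates the pair gives up its weight. It has $n-2$ *repairs*, obtained by swapping $u$ or $v$ with a third node from the opposite cluster. Half of its weight is divided equally among the repairs, and the other half is discarded.

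Let $\theta_t$ be the fraction of the total weight that separates the $t$-th pair. The total weight is multiplied by $1-\theta_t/2$, and the normalized weight of a non-separating bisection does not decrease. So the algorithm can maintain a sample from the normalized weights by moving only when its own bisection separates the pair. It moves after serving the request, and its expected cost is at most $(n+1)\sum_t\theta_t$.

To bound this sum, we follow a chain of repairs from the starting bisection and track the number of nodes that it places differently from the optimum. Suppose the chain's current bisection separates $\{u,v\}$.

- If the optimum keeps the pair together, then exactly one endpoint is misplaced. By balance, the opposite cluster contains a misplaced third node. Swapping these two nodes lowers the count by $2$.
- Otherwise the optimum pays $1$, and an arbitrary repair raises the count by at most $2$.

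The count starts at zero, and each migration of the optimum raises it by at most $1$. The chain thus makes at most $2\,\mathsf{OPT}$ repairs, so the final total weight is at least $(2n)^{-2\mathsf{OPT}}$. Hence $\sum_t\theta_t\le4\,\mathsf{OPT}\ln(2n)$, which gives ratio $O(n\log n)$.

For general $\alpha$, pass each request to this algorithm independently with probability $1/\alpha$. The true expected cost is $\alpha$ times the expected unit-price cost on the sampled requests. The optimal solution, replayed on the sampled requests at unit price, has expected cost at most $\mathsf{OPT}/\alpha$. The ratio is therefore unchanged. ∎

## 5 Discussion and Open Questions

Together with [AGGT20, Sel20], our results show that the optimal ratio for chasing convex bodies is $\Theta(d)$ in every norm. In Euclidean space, the remaining asymptotic gap concerns the horizon. Each application of Lemma 4.1 multiplies the length of the game by a polynomial in $d$, and this is the source of the factor $\sqrt{\log d}$ in Theorem 1.4.

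**Question 5.1.** *Can a ratio of $\Omega(d)$ be forced in Euclidean space with only $2^{O(d)}$ requests?*

**The constant.** The Euclidean ratio lies between $d/10^4$ and $d$. It is open whether it equals $(1-o(1))d$.

**Online bisection.** Theorem 1.6 places the exponent of the randomized ratio between $1/2$ and $1$. Our construction balances the number of blocks, which limits the number of rounds, against their size, which limits the penalty for a failed test. We suspect that $1/2$ is the true exponent, but we have no proof. It is also open whether the $O(n\log n)$ bound can be achieved in polynomial time.
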